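\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\pt}{pt}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\bV}{\mathbb V}
\newcommand{\cB}{\mathcal B}
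\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cHom}{\mathcal{H}om}

\title{Verlinde Spaces and Strange Duality\\ for Partial Flag Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Witten's correspondence between the quantum cohomology of Grassmannians and Verlinde spaces to all partial flag varieties $\Fl(r_1,\dots,r_k;n)$, in genus zero. After a twist by one determinant line bundle, the bundles which define quantum K invariants on the hyperquot scheme have no higher cohomology, and the character of their space of sections is the equivariant cohomological Gromov--Witten invariant. The same holds for arbitrary Schubert conditions. Every structure constant of the quantum cohomology ring is thus the dimension of a space of theta functions, and we prove a strange duality for these spaces. The proofs rest on a pushforward theorem, valid over all positions of the reference flags, and they do not use the Verlinde formula.
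\end{abstract}

\noindent\emph{Key words:} quantum K theory; partial flag varieties; hyperquot schemes; strange duality

\noindent\emph{2020 Mathematics Subject Classification:} 14M15; 14N35; 14H60; 14F17

\section{Introduction}

Put $V=\C^n$ and $G=\GL(V)$, and let $X=\Fl(r_1,\dots,r_k;n)$ be a variety of partial flags in $V$. For an effective degree $d=(d_1,\dots,d_k)$, the space $\Mor_d$ of maps $\bP^1\to X$ is compactified by the hyperquot scheme $H_d$. On $\bP^1\times H_d$ there is a universal chain of subsheaves
\[
0=\cS_0\subset\cS_1\subset\dots\subset\cS_k\subset\cS_{k+1}=V\otimes\cO ,
\]
where $\cS_j$ has rank $r_j$ and degree $-d_j$, with $r_{k+1}=n$ and $d_{k+1}=0$. For $\gamma_1,\dots,\gamma_m\in H^*_G(X)$ we write $\langle\gamma_1,\dots,\gamma_m\rangle_d$ for the coefficient of $q^d$ in $\int_X\gamma_1\star\dots\star\gamma_m$, the product being taken in equivariant quantum cohomology. We identify $H^*_G(\pt)$ with the ring of characters of the representations which are polynomial in $V^\vee$, by matching $c_a(V^\vee)$ with $\wedge^aV^\vee$.

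The quantum cohomology of $X$ has a presentation by a tridiagonal determinant \cite{CF,Kim}. Amini, Huq-Kuruvilla, Mihalcea, Orr and Xu \cite{AHMOX} found a presentation of the same shape for its quantum K ring, with exterior powers in place of Chern classes. For Grassmannians, a much more direct link between the two theories is known. Witten \cite{Witten} and Agnihotri \cite{Agn} showed that the Gromov--Witten invariants of $\Gr(r,n)$ are Verlinde numbers, that is, dimensions of spaces of parabolic theta functions of rank $r$ and level $n-r$. This correspondence underlies the proofs of strange duality by Belkale \cite{BelSD} and by Marian and Oprea \cite{MO}. It also led Ruan and Zhang \cite{RZ} to study quantum K invariants twisted by determinant line bundles.

For $k\ge2$ we know of such a statement in the literature only when $d=0$. There, Watanabe \cite{Wat} expressed Schubert structure constants as dimensions of spaces of homomorphisms between Borel modules, and Lam's recent rule \cite{Lam} extracts a basis from a space of this kind. Here we treat all $X$ and all $d$. Fix distinct points $p_1,\dots,p_m\in\bP^1$ with $m\ge3$, and define a line bundle on $H_d$ by
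\begin{equation}\label{E:theta}
\Theta=\bigotimes_{j=1}^k\det R\Gamma\bigl(\bP^1,\cS_j^\vee\otimes P_j\bigr)^{-1},
\end{equation}
where $P_j$ is any fixed vector bundle on $\bP^1$ of rank $r_{j+1}-r_j$ and degree $d_j-d_{j+1}$. Our first result says that the twist by $\Theta$ turns quantum K theory into quantum cohomology, at the level of vector spaces.

\begin{Theorem}[Theorem~\ref{thm:hq}]\label{thm:hq-intro}
For any $1\le j_i\le k$ and $0\le a_i\le r_{j_i}$, the vector bundle
\[
\Theta\otimes\wedge^{a_1}\cS_{j_1}^\vee|_{p_1}\otimes\dots\otimes\wedge^{a_m}\cS_{j_m}^\vee|_{p_m}
\]
on $H_d$ has no higher cohomology. The character of its space of sections is the equivariant Gromov--Witten invariant $\langle c_{a_1}(\cS_{j_1}^\vee),\dots,c_{a_m}(\cS_{j_m}^\vee)\rangle_d$.
\end{Theorem}

Now let $w_1,\dots,w_m\in S_n$ be permutations with descents in $\{r_1,\dots,r_k\}$, and let $\mathfrak S_{w_i}\in H^*_G(X)$ be their Schubert polynomials. The \emph{parabolic Laumon space} $Z$ parametrizes chains $S_\bullet\in H_d$ together with filtrations
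\begin{equation}\label{E:filt}
0=S^i_{j,0}\subset\dots\subset S^i_{j,n}=S_j|_{p_i},\qquad \dim S^i_{j,b}=\#\{c\le r_j: w_i(c)>n-b\},
\end{equation}
for $1\le j\le k+1$, which are preserved by the maps $S_j|_{p_i}\to S_{j+1}|_{p_i}$. For $j=k+1$ these are complete flags in $V$, so there is a projection $\pi\colon Z\to\Fl(n)^m$. Its general fiber compactifies the space of maps which meet the $m$ Schubert conditions. Set
\begin{equation}\label{E:L}
\cL=\Theta\otimes\bigotimes_{i=1}^m\bigotimes_{j=1}^k\ \bigotimes_{r_j<c\le r_{j+1}}\bigl(\det\cS^i_{j,n-w_i(c)}\bigr)^{-1},\qquad
e=\sum_{i=1}^m\ell(w_i)-\dim H_d .
\end{equation}
We call $\bV=H^0(Z,\cL)$ the \emph{Verlinde space}. Our main result is the following.

\begin{Theorem}[Theorem~\ref{thm:main}]\label{thm:main-intro}
The line bundle $\cL$ has no higher cohomology and no higher direct images under $\pi$, and the character of $\bV$ is $\langle\mathfrak S_{w_1},\dots,\mathfrak S_{w_m}\rangle_d$. If $e=0$, then $\pi_*\cL=\bV\otimes\cO$ is a trivial vector bundle, whose rank is the Gromov--Witten invariant.
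\end{Theorem}

The last assertion holds over all of $\Fl(n)^m$, including the flags for which the Schubert problem has infinitely many solutions.

The formula for $\cL$ does not involve $V$. It therefore defines a line bundle on the moduli stack $\cM$ of chains of vector bundles $S_1\subset\dots\subset S_k$ with filtrations as in \eqref{E:filt}. For $k=1$ this is the stack of parabolic bundles of rank $r_1$, with a theta bundle of level $n-r_1$. Put $\cL'=\omega_\pi\otimes\cL^{-1}$ and $\bV'=H^0(Z,\cL')$.

\begin{Theorem}[Theorem~\ref{thm:sd}]\label{thm:sd-intro}
Let $e=0$. There is a canonical determinantal section $\vartheta$ of $\cL\boxtimes\cL'$ on $Z\times Z$, and it induces an isomorphism $(\bV')^\vee\to\bV$. Moreover $H^0(\cM,\cL)=\bV$, so that
\[
\dim H^0(\cM,\cL)=\langle\mathfrak S_{w_1},\dots,\mathfrak S_{w_m}\rangle_d .
\]
\end{Theorem}

To prove these theorems, we build $Z$ by a sequence of Grassmann bundles and zero loci. With the right determinant twist, the pushforward along each step sends polynomial functors of the dual tautological bundles to polynomial functors. It changes their degree exactly as the Gysin map changes cohomological degree. Since there are no polynomial functors of negative degree, a whole range of bundles is acyclic. An induction on degeneracy loci then gives the vanishing in all other degrees.

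Our results are confined to type $A$ and genus zero. They concern twisted K-theoretic invariants, and they do not give a combinatorial rule for the structure constants of the untwisted quantum K ring, whose positivity was recently proved in \cite{BCMP}.

\subsection{Sources of the arguments}
The proofs use only Bott's theorem, Fulton's formula for degeneracy loci, and standard facts about stable maps and parabolic sheaves. These are recalled in Section~\ref{sec:prelim}. We do not assume the known cases $k=1$ or $d=0$.

Several ideas are borrowed. Embedding a Quot scheme in a product of Grassmannians is due to Str\o mme \cite{Str}, and it was combined with Bott's theorem in \cite{MOS}. The identity in Lemma~\ref{lem:num} has the same origin as the exceptional Riemann--Roch formula of \cite{BEST}. Proposition~\ref{prop:van} adapts the regularity argument for Ulrich sheaves \cite{ES}. The diagonal matrix of theta functions in Section~\ref{sec:sd} is the device of \cite{BelInv,BelSD,DSW,MO}. In those papers the matching upper bound comes from comparing two numerical formulas. Here it comes from Theorem~\ref{thm:main-intro}.

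\section{Preliminaries}\label{sec:prelim}

\subsection{Grassmann bundles}
We work over $\C$, and $\bS_\lambda$ denotes a Schur functor. We need one case of Bott's theorem; see \cite[Chapter~4]{Wey}.

\begin{Proposition}[Bott]\label{prop:bott}
Let $M$ be a vector bundle of rank $u+v$, and let $g$ be the Grassmann bundle of rank $u$ subbundles $U\subset M$. For a partition $\lambda$ with at most $u$ parts,
\[
Rg_*\bigl((\det U)^{v}\otimes\bS_\lambda U^\vee\bigr)=
\begin{cases}\bS_{(\lambda_1-v,\dots,\lambda_u-v)}M^\vee,&\lambda_u\ge v,\\ 0,&\lambda_u<v.\end{cases}
\]
\end{Proposition}

\subsection{Equivariant quantum cohomology of flag varieties}
The variety $\Mor_d$ is smooth and irreducible \cite{KP}. Marking $p_1,\dots,p_m$ embeds it in the space of stable maps. Its closure $M_d$ is the fiber of $\overline{M}_{0,m}(X,d)\to\overline M_{0,m}$ over $(p_1,\dots,p_m)$, and the splitting axiom gives
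\begin{equation}\label{E:gw}
\langle\gamma_1,\dots,\gamma_m\rangle_d=\int_{M_d}\mathrm{ev}_1^*\gamma_1\cdots\mathrm{ev}_m^*\gamma_m ;
\end{equation}
see \cite{FP,Kim}. We also write $\cS_j$ for the tautological bundles on $X$, and we let $x_1,\dots,x_{r_j}$ be the Chern roots of $\cS_j^\vee$. The class $\mathfrak S_w=\mathfrak S_w(x)\in H^*_G(X)$ lifts the Schubert class of codimension $\ell(w)$. Let $\Omega_w\subset X\times\Fl(n)$ be the closure of the $G$-orbit
\[
\Omega^\circ_w=\bigl\{(S_\bullet,F_\bullet):\ \dim(S_j\cap F_b)=\#\{c\le r_j:w(c)>n-b\}\text{ for all }j,b\bigr\}.
\]

\begin{Lemma}\label{lem:schub}
The pushforward of $[\Omega_w]\cdot\prod_{b=1}^{n-1}c_b(F_b^\vee)$ to $H^*_G(X)$ is $\mathfrak S_w$.
\end{Lemma}

\begin{proof}
Let $y_1,\dots,y_b$ be the Chern roots of $F_b^\vee$. By \cite{Ful}, the class $[\Omega_w]$ is the double Schubert polynomial $\mathfrak S_w(x;y_n,\dots,y_1)$, which has degree at most $b-1$ in $y_b$. After multiplication by $\prod_b c_b(F_b^\vee)=\prod_b y_b^{n-b}$, every $y_b$ has exponent at most $n-1$. The pushforward antisymmetrizes in $y$ and divides by the Vandermonde determinant, so it kills the monomials with a repeated exponent. The remaining monomials have degree $\binom n2$ in $y$. Hence only the term $\mathfrak S_w(x;0)\prod_b y_b^{n-b}$ contributes.
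\end{proof}

\subsection{Parabolic sheaves}\label{sec:par}
A \emph{parabolic bundle} is a vector bundle $S$ on $\bP^1$ with filtrations $0=S^i_0\subset\dots\subset S^i_n=S|_{p_i}$, in which equalities are allowed. Morphisms preserve the filtrations. Let $C$ be the stack obtained from $\bP^1$ by taking an $n$-th root at each $p_i$, and let $\chi$ be the Euler form on $\K(C)$. We use the following facts; see \cite{Bor,GL,Hei}, and \cite[Section~3]{GHS} for stacks of extensions.

\begin{enumerate}\itemsep=0pt
\item[(P1)] Vector bundles on $C$ are the same as parabolic bundles, and their classes in $\K(C)$ record the rank, the degree and the numbers $\dim S^i_b$. A subsheaf of a parabolic bundle $E$ is a parabolic bundle $S$ with a morphism $S\to E$ which is injective on the underlying sheaves. The quotient is a vector bundle on $C$ exactly when $S$ is a subbundle with the induced filtrations.
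\item[(P2)] The groups $\Ext^h$ vanish for $h\ge2$, and every coherent sheaf is an extension of a vector bundle by a torsion sheaf. If $\tau$ is the class of a torsion sheaf, then $\chi(\tau,\tau)\ge0$, with equality only for multiples of the class of an ordinary point.
\item[(P3)] The stack $\Coh_\beta$ of sheaves of class $\beta$ is smooth of dimension $-\chi(\beta,\beta)$. The stack of short exact sequences with subsheaf of class $\beta$ and quotient of class $\gamma$ is a vector bundle stack over $\Coh_\beta\times\Coh_\gamma$, of relative dimension $-\chi(\gamma,\beta)$.
\end{enumerate}

Fix an integer $N\ge\max(1,d_1,\dots,d_k)$. For a family $S$ of parabolic bundles with $H^1(\bP^1,S(N-1))=0$ on each fiber, put $A_S=H^0(\bP^1,S(N-1))$ and $B_S=H^0(\bP^1,S(N))$. This applies to every subsheaf of $V\otimes\cO$ of degree $-d_j$. There is a functorial exact sequence on $\bP^1$,
\begin{equation}\label{E:res}
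0\to A_S\otimes\cO(-N-1)\to B_S\otimes\cO(-N)\to S\to0 .
\end{equation}
For two such families, the following holds in the K theory of the base:
\begin{equation}\label{E:rhom}
\begin{aligned}
\RHom_C(S,S')={}&\Hom(B_S,B_{S'})+\Hom(A_S,A_{S'})-2\Hom(A_S,B_{S'})\\
&+\sum_{i=1}^m\sum_{b=1}^{n-1}\bigl(\Hom(S^i_b,S'^{\,i}_b)-\Hom(S^i_b,S'^{\,i}_{b+1})\bigr).
\end{aligned}
\end{equation}
Indeed, the first line is $\RHom_{\bP^1}(S,S')$, by \eqref{E:res} and the relation $H^0(S'(N+1))=2B_{S'}-A_{S'}$. The second line subtracts, at each $p_i$, the space of maps of fibers modulo the filtered ones.

\section{Towers and their theta bundles}\label{sec:towers}

A \emph{tower} is a smooth projective $G$-scheme $Y$ of pure dimension, with a list of equivariant vector bundles called \emph{tautological}. It is built from the point, with the list $\{V\}$, by steps of three kinds. We require every stage to be smooth, and bundles already in the list are pulled back.
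\begin{enumerate}\itemsep=0pt
\item[(T1)] Add to the list a direct sum of tautological bundles, or the quotient of a tautological bundle by a tautological subbundle.
\item[(T2)] Pass to a Grassmann bundle of subbundles $U\subset M$, with $M$ tautological, and add $U$ to the list.
\item[(T3)] Pass to the zero scheme of an invariant regular section of $\Hom(A,B)$, with $A$ and $B$ tautological.
\end{enumerate}

Let $Y_0$ be an earlier stage of $Y$. Summing over the steps from $Y_0$ to $Y$, put
\[
\bT_{Y/Y_0}=\sum_{\rm(T2)}U^\vee\boxtimes(M/U)-\sum_{\rm(T3)}A^\vee\boxtimes B\ \in\K(Y\times Y).
\]
Then $\det\bT_{Y/Y_0}^{-1}=\Theta_{Y/Y_0}\boxtimes\Theta'_{Y/Y_0}$, where
\[
\Theta_{Y/Y_0}=\bigotimes_{\rm(T2)}(\det U)^{\rk M/U}\otimes\bigotimes_{\rm(T3)}(\det A)^{-\rk B},\qquad
\Theta'_{Y/Y_0}=\bigotimes_{\rm(T2)}(\det M/U)^{-\rk U}\otimes\bigotimes_{\rm(T3)}(\det B)^{\rk A}.
\]
On the diagonal, $\bT_{Y/Y_0}$ is the relative tangent class, so $\Theta_{Y/Y_0}\otimes\Theta'_{Y/Y_0}=\omega_{Y/Y_0}$. We omit $Y_0$ when it is the point.

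Let $\Pol_s(Y)$ be the smallest triangulated subcategory of $D^b(Y)$ which is closed under direct summands and contains all tensor products of $s$ duals of tautological bundles. Thus $\Pol_0(Y)$ is generated by $\cO_Y$, and we set $\Pol_s(Y)=0$ for $s<0$.

\begin{Lemma}\label{lem:deg}
The map $g\colon Y\to Y_0$ satisfies
\[
Rg_*\bigl(\Theta_{Y/Y_0}\otimes\Pol_s(Y)\bigr)\subset\Pol_{s-\dim Y+\dim Y_0}(Y_0).
\]
In particular, $H^*(Y,\Theta_Y\otimes P)=0$ whenever $P\in\Pol_s(Y)$ and $s<\dim Y$.
\end{Lemma}

\begin{proof}
By the projection formula it suffices to treat a single step, and a generator of $\Pol_s(Y)$. A step (T1) does not change $\Pol_s$.

For (T2), a generator is a direct sum of bundles $\bS_\lambda U^\vee\otimes g^*P$ with $P\in\Pol_{s-|\lambda|}(Y_0)$. Proposition~\ref{prop:bott} replaces $\bS_\lambda U^\vee$ by zero, or by a Schur functor of $M^\vee$ of degree $|\lambda|-\rk U\cdot\rk M/U$. The latter is a summand of a tensor power of $M^\vee$.

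For (T3), a generator is the restriction of some $P\in\Pol_s(Y_0)$. By the Koszul resolution and the Cauchy formula, its twisted pushforward is resolved by sums of bundles
\[
(\det A)^{-\rk B}\otimes\bS_\mu A\otimes\bS_{\mu'}B^\vee\otimes P=\bS_{\mu^c}A^\vee\otimes\bS_{\mu'}B^\vee\otimes P .
\]
Here $\mu$ lies in the $\rk A\times\rk B$ rectangle, $\mu^c$ is its complement, and $\mu'$ is its transpose. These bundles belong to $\Pol_{s+\rk A\cdot\rk B}(Y_0)$.
\end{proof}

Let $f$ be a polynomial in symbols $e_a(E^\vee)$, with $E$ tautological. Write $f^K\in\K_G(Y)$ for the result of substituting $\wedge^aE^\vee$, and $f^H\in H^*_G(Y)$ for the result of substituting $c_a(E^\vee)$.

\begin{Lemma}\label{lem:num}
The character of $\chi(Y,\Theta_Y\otimes f^K)$ is $\int_Yf^H$.
\end{Lemma}

\begin{proof}
We check that each step replaces $f$ by a polynomial in the earlier symbols, and that this polynomial is the same in both theories. For (T1) this holds because total exterior powers and total Chern classes satisfy the same Whitney formula.

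For the other steps, let $z_a$ stand for the Chern roots of the dual bundles, in either theory. For (T2), let $z_1,\dots,z_{u+v}$ be the roots of $M^\vee$, where $u=\rk U$. The twisted K-theoretic pushforward is
\[
\sum_{|I|=u}\frac{f(z_I)\prod_{a\in I}z_a^{-v}}{\prod_{a\in I,\,b\notin I}(1-z_b/z_a)}=\sum_{|I|=u}\frac{f(z_I)}{\prod_{a\in I,\,b\notin I}(z_a-z_b)},
\]
and the right side is the formula for the Gysin map. For (T3), let $z_a$ and $z_b$ run over the roots of $A^\vee$ and of $B^\vee$. The twisted pushforward multiplies $f$ by $\prod_{a,b}z_a(1-z_b/z_a)=\prod_{a,b}(z_a-z_b)$, which is the formula for the Euler class of $\Hom(A,B)$.
\end{proof}

Call a list $E_1,\dots,E_s$ of vector bundles on $Y$ \emph{movable} if the following holds. Whenever $0\le a_i\le\rk E_i$ and $\sum a_i\ge\dim Y$, there are maps
\[
\phi_i\colon W_i\otimes\cO_Y\to E_i,\qquad \dim W_i=\rk E_i-a_i+1,
\]
such that at all but finitely many points of $Y$, some $\phi_i$ is injective on the fiber. By the Bertini--Kleiman theorem, any list of globally generated bundles is movable.

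\begin{Proposition}\label{prop:van}
Let $E_1,\dots,E_s$ be movable, and put $E(a)=\bigotimes_i\wedge^{a_i}E_i$.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] If every $E_i^\vee$ is tautological, then $\Theta_Y\otimes E(a)$ has no higher cohomology, for all $a$.
\item[$(b)$] If every $E_i$ is tautological, then $\Theta'_Y\otimes E(a)$ has no higher cohomology, for all $a$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\Lambda$ be $\Theta_Y$ in case (a) and $\Theta'_Y$ in case (b). We use induction on $|a|=\sum a_i$. If $|a|<\dim Y$, then $\Lambda\otimes E(a)$ is acyclic. This is Lemma~\ref{lem:deg} in case (a), and its Serre dual in case (b).

Let $|a|\ge\dim Y$, and choose the maps $\phi_i$. Let $K_i$ be the $a_i$-th exterior power of the two-term complex $\phi_i$, namely
\[
\Sym^{a_i}W_i\otimes\cO_Y\to\dots\to W_i\otimes\wedge^{a_i-1}E_i\to\wedge^{a_i}E_i ,
\]
with its last term in degree $0$. Where $\phi_i$ is injective on fibers, $K_i$ resolves $\wedge^{a_i}\operatorname{coker}\phi_i$. This is zero, because the cokernel has rank $a_i-1$. So $K=\Lambda\otimes\bigotimes_iK_i$ is exact outside a finite set. As $K$ lies in degrees $\le0$, its hypercohomology vanishes in positive degrees.

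The degree $0$ term of $K$ is the subcomplex $\Lambda\otimes E(a)$. The quotient complex $K^-$ lies in degrees $\le-1$, and its terms are sums of bundles $\Lambda\otimes E(a')$ with $|a'|<|a|$. By induction, $H^h(Y,K^-)=0$ for $h\ge0$. For $h\ge1$, the outer terms of the exact sequence
\[
H^{h-1}(Y,K^-)\to H^h\bigl(Y,\Lambda\otimes E(a)\bigr)\to H^h(Y,K)
\]
therefore vanish.
\end{proof}

\section{Parabolic Laumon spaces are towers}\label{sec:laumon}

Let $\alpha\in\K(C)$ be the class of a parabolic structure on $V\otimes\cO$. The structures $E$ of class $\alpha$ form a product $\cB$ of $m$ flag varieties. Given a decomposition $\alpha=\beta_1+\dots+\beta_{k+1}$, let $Z(\beta)\to\cB$ be the projective scheme of chains of subsheaves $0=S_0\subset\dots\subset S_{k+1}=E$ on $C$ with $[S_j/S_{j-1}]=\beta_j$. Let $Z^\circ(\beta)$ be the open subset where all $S_j/S_{j-1}$ are vector bundles.

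\begin{Proposition}\label{prop:smooth}
The scheme $Z(\beta)$ is smooth of pure dimension $\dim\cB+\sum_{i<j}\chi(\beta_i,\beta_j)$. If each $\beta_j$ is the class of a nonzero vector bundle, then each $\Coh_{\beta_j}$ is irreducible, and $Z^\circ(\beta)$ is dense in $Z(\beta)$.
\end{Proposition}

\begin{proof}
By (P3), the stack of all chains with these classes is smooth over $\prod_j\Coh_{\beta_j}$, and has dimension $-\sum_{i\le j}\chi(\beta_j,\beta_i)$. The quotient $[\cB/G]$ is open in $\Coh_\alpha$, and its preimage in this stack is $[Z(\beta)/G]$. The first assertion follows, since $\dim\cB-\dim G=-\chi(\alpha,\alpha)$.

Let $\gamma$ be the class of a nonzero vector bundle. By (P3), the sheaves in $\Coh_\gamma$ whose torsion subsheaf has class $\tau\ne0$ form a locus of codimension at least
\[
-\chi(\tau,\gamma-\tau)=\chi(\tau,\tau)-\chi(\tau,\gamma).
\]
We have $\chi(\tau,\tau)\ge0$. Also $\chi(\tau,\gamma)\le0$, because a torsion sheaf has no maps to a vector bundle. If $\chi(\tau,\tau)=0$, then $\tau$ is $t>0$ times the class of an ordinary point, and $\chi(\tau,\gamma)=-t\rk\gamma<0$. So the codimension is positive, and vector bundles are dense in $\Coh_\gamma$. They form a flag bundle over the irreducible stack of vector bundles on $\bP^1$ of given rank and degree, so $\Coh_\gamma$ is irreducible. Finally, the preimage of a dense open substack under a smooth map is dense.
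\end{proof}

\begin{Proposition}\label{prop:tower}
Suppose that $Z(\beta)$ is nonempty, and that $S_j$ has rank $r_j$ and degree $-d_j$ on $\bP^1$. Then $Z(\beta)$ is a tower having $\cB$ as a stage, the bundles $\cS^i_{j,b}$ are tautological, and
\begin{equation}\label{E:T}
\bT_{Z(\beta)/\cB}=\sum_{j=1}^k\RHom_C\bigl(\cS_j,\cS'_{j+1}/\cS'_j\bigr),
\end{equation}
where the primes indicate pullback from the second factor of $Z(\beta)\times Z(\beta)$.
\end{Proposition}

\begin{proof}
The variety $\cB$ is obtained by steps (T2), choosing each member of a flag inside the next one. We then choose $S_k,\dots,S_1$ in this order. Suppose that $R=\cS_{j+1}$ has been constructed, and that $A_R$, $B_R$ and all $R^i_b$ are tautological. This holds for $j=k$, when $A_R$ and $B_R$ are sums of copies of $V$. We construct $S=\cS_j$.

\emph{The underlying sheaf.} Choose a subbundle $B\subset B_R$ of rank $r_j(N+1)-d_j$, and then a subbundle $A\subset A_R\oplus B\oplus B$ of rank $r_jN-d_j$. With $t_0,t_1$ the coordinates on $\bP^1$, pass to the zero scheme of
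\[
A\to B_R\oplus B_R,\qquad (a,b_0,b_1)\mapsto(t_0a-b_0,\ t_1a-b_1).
\]
It parametrizes the pairs of subbundles $A\subset A_R$ and $B\subset B_R$ with $t_0A+t_1A\subset B$.

For such a pair, the first map in the sequence \eqref{E:res} for $R$ restricts to a subbundle inclusion $A\otimes\cO(-N-1)\to B\otimes\cO(-N)$. Its cokernel $S$ is a vector bundle of rank $r_j$ and degree $-d_j$, with $A_S=A$ and $B_S=B$, and it maps to $R$. This map is injective on each copy of $\bP^1$. Otherwise its image $I$ would be a subsheaf of $V\otimes\cO$ of rank less than $r_j$, giving
\[
r_j(N+1)-d_j=\rk B\le h^0(I(N))\le(r_j-1)(N+1),
\]
which contradicts $N\ge d_j$. Conversely, a family of subsheaves $S\subset R$ of this rank and degree is recovered from $(A_S,B_S)$ by \eqref{E:res}. So the zero scheme parametrizes these subsheaves. By \eqref{E:res} again, $S^i_n=S|_{p_i}$ is a quotient of $B$ by $A$, and we add it to the list.

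\emph{The filtrations.} For each $i$, and for $b=n-1,\dots,1$, choose a subbundle $S^i_b\subset R^i_b\oplus S^i_{b+1}$ of the prescribed rank. Then pass to the zero scheme of the difference of the two maps $S^i_b\to R^i_{b+1}$. Since $R^i_b$ is a subbundle of $R^i_{b+1}$, this zero scheme parametrizes the subbundles of $S^i_{b+1}$ which map into $R^i_b$.

By \eqref{E:rhom}, these steps contribute $\RHom_C(S,R')-\RHom_C(S,S')$ to $\bT$. This gives \eqref{E:T}.

\emph{Regularity.} At any intermediate zero scheme, set the $S^i_b$ which have not yet been chosen equal to $0$. By (P1), the zero scheme is then itself a space of chains $S\subset S_{j+1}\subset\dots\subset E$ with prescribed classes. Proposition~\ref{prop:smooth} shows that it is smooth, and that its dimension exceeds that of the space of chains $S_{j+1}\subset\dots\subset E$ by $\chi(S,R)-\chi(S,S)$. Taking ranks in \eqref{E:rhom}, this is the expected dimension after the steps made so far. Hence every section used is regular.
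\end{proof}

We apply this in two cases. If all filtrations are zero until their last term, then $\cB$ is a point and $Z(\beta)=H_d$. By \eqref{E:T}, the bundle $\Theta_{H_d}$ is the bundle $\Theta$ of \eqref{E:theta}.

If the filtrations have the dimensions \eqref{E:filt}, then $\cB=\Fl(n)^m$ and $Z(\beta)=Z$. Each $\beta_j$ is the class of a nonzero vector bundle, and by (P1),
\begin{equation}\label{E:open}
Z^\circ=\bigl\{(f,F^1,\dots,F^m)\in\Mor_d\times\cB:\ (f(p_i),F^i)\in\Omega^\circ_{w_i}\text{ for all }i\bigr\}.
\end{equation}
Thus $Z$ is a smooth irreducible projective variety of dimension $\dim\cB-e$. The dimension of $S^i_{j+1,b+1}/S^i_{j+1,b}$ exceeds that of $S^i_{j,b+1}/S^i_{j,b}$ by the number of $c$ with $r_j<c\le r_{j+1}$ and $w_i(c)=n-b$. So \eqref{E:rhom}, \eqref{E:T} and \eqref{E:L} give
\begin{equation}\label{E:LL}
\Theta_{Z/\cB}=\cL,\qquad\Theta'_{Z/\cB}=\cL'.
\end{equation}

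\section{Verlinde spaces for partial flag varieties}

\subsection{Exterior powers of tautological bundles}

\begin{Theorem}\label{thm:hq}
The bundle $\Theta\otimes\bigotimes_{i=1}^m\wedge^{a_i}\cS_{j_i}^\vee|_{p_i}$ on $H_d$ has no higher cohomology, and its space of sections has character $\langle c_{a_1}(\cS_{j_1}^\vee),\dots,c_{a_m}(\cS_{j_m}^\vee)\rangle_d$.
\end{Theorem}

\begin{proof}
Let $I\subset H_d\times\bP(V^\vee)^m$ be the zero scheme of the natural section of $\bigoplus_i\cS_{j_i}^\vee|_{p_i}\otimes\cO_i(1)$. Its points are the tuples $(S_\bullet,\xi^1,\dots,\xi^m)$ in which $\xi^i$ pulls back to zero on $S_{j_i}|_{p_i}$. Over $\Mor_d$ it is smooth and irreducible of codimension $\sum r_{j_i}$. We claim that this open part is dense in $I$.

Consider parabolic structures whose filtration at $p_i$ has a single intermediate term. We take this term to be all of $S_j|_{p_i}$ for $j\le j_i$, and a hyperplane in $S_j|_{p_i}$ for $j_i<j\le k+1$. The classes $\beta_j$ are classes of nonzero vector bundles. There is a map $Z(\beta)\to I$, and it sends the dense subset $Z^\circ(\beta)$ into the part over $\Mor_d$. So it suffices to show that this map is surjective.

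Given a point of $I$ and an index $i$, put $\xi_{k+1}=\xi^i$. For $j=k,\dots,j_i+1$, let $\xi_j$ be the pullback of $\xi_{j+1}$ to $S_j|_{p_i}$ if this is nonzero. Otherwise let $\xi_j$ be any nonzero functional which vanishes on the image of $S_{j-1}|_{p_i}$. The hyperplanes $\ker\xi_j$ map into one another and contain the image of $S_{j_i}|_{p_i}$. They give a point of $Z(\beta)$, and the claim follows.

Take general subspaces $W_i\subset V^\vee$ of dimension $r_{j_i}-a_i+1$. By the claim and Kleiman's theorem, the part of $I$ over $\prod\bP(W_i)$ has dimension at most $\dim H_d-\sum a_i$. Its image in $H_d$ is the locus where none of the maps $W_i\to\cS_{j_i}^\vee|_{p_i}$ is injective. So the bundles $\cS_{j_i}^\vee|_{p_i}$ form a movable list, and Proposition~\ref{prop:van} gives the vanishing.

By Lemma~\ref{lem:num}, the character is $\int_{H_d}\prod_ic_{a_i}(\cS_{j_i}^\vee|_{p_i})$. This is the coefficient of the basis element $\prod_ic_1(\cO_i(1))^{r_{j_i}-a_i}$ in the pushforward of $[I]$ to $H^*_G(\bP(V^\vee)^m)$. The analogous zero scheme in $M_d\times\bP(V^\vee)^m$ is a fiber bundle over $M_d$. It shares a dense open subset with $I$, so it has the same pushforward. Now apply \eqref{E:gw}.
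\end{proof}

\begin{Example}
For $X=\bP^{n-1}$ we have $H_d=\bP(V^{\oplus(d+1)})$. Let $D$ be its dimension. Then $\Theta=\cO(-D)$ and $\cS_1^\vee|_{p_i}=\cO(1)$, so the space of sections is $\Sym^{m-D}(V^{\oplus(d+1)})^\vee$. It is zero for $m<D$ and one-dimensional for $m=D$, in agreement with the relation $x_1^n=q$.
\end{Example}

\begin{Example}
The points must be distinct. In the quantum cohomology of $\Gr(2,3)$ one has $h_3(x_1,x_2)=-q$, and $e_2(x_1,x_2)$ is the class of a point. By Lemma~\ref{lem:num} and the last paragraph of the proof,
\[
\chi\bigl(H_1,\Theta\otimes\Sym^3\cS_1^\vee|_p\otimes\wedge^2\cS_1^\vee|_p\bigr)=-1 .
\]
This bundle is a direct summand of $\Theta\otimes(\cS_1^\vee|_p)^{\otimes5}$, which therefore has higher cohomology.
\end{Example}

\subsection{Schubert conditions}

\begin{Theorem}\label{thm:main}
For all $d$ and $w_1,\dots,w_m$, the following hold.
\begin{enumerate}\itemsep=0pt
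\item[$(a)$] The line bundles $\cL$ and $\cL'$ have no higher cohomology, and no higher direct images under $\pi$.
\item[$(b)$] The character of $\bV$ is $\langle\mathfrak S_{w_1},\dots,\mathfrak S_{w_m}\rangle_d$.
\item[$(c)$] If $\pi$ is generically finite onto its image, then $\pi_*\cL$ is a Cohen--Macaulay sheaf with support $\pi(Z)$. Otherwise $\pi_*\cL=0$.
\item[$(d)$] If $e=0$, then $\pi_*\cL=\bV\otimes\cO$ and $\pi_*\cL'=\bV'\otimes\cO$. Both have rank $\deg\pi=\langle\mathfrak S_{w_1},\dots,\mathfrak S_{w_m}\rangle_d$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(a) On $\cB=\Fl(n)^m$ we have
\[
\Theta_\cB^{-1}=\bigotimes_{i=1}^m\bigotimes_{b=1}^{n-1}\det(F^i_b)^\vee,\qquad
(\Theta'_\cB)^{-1}=\bigotimes_{i=1}^m\bigotimes_{b=1}^{n-1}\det(V/F^i_b),
\]
and both are ample. The bundles $(F^i_b)^\vee$ and $V/F^i_b$ are globally generated, and we may add $V/F^i_b$ to the tautological list. By Proposition~\ref{prop:van} and \eqref{E:LL}, for every $s\ge0$ the line bundles
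\[
\Theta_Z\otimes\pi^*\Theta_\cB^{-s-1}=\cL\otimes\pi^*\Theta_\cB^{-s},\qquad
\Theta'_Z\otimes\pi^*(\Theta'_\cB)^{-s-1}=\cL'\otimes\pi^*(\Theta'_\cB)^{-s}
\]
have no higher cohomology. Taking $s=0$ gives the first assertion. Taking $s$ large gives the second, by the Leray spectral sequence and Serre's theorem.

(b) By (a) and Lemma~\ref{lem:num}, the character of $\bV$ is $\int_Z\prod_{i}\prod_{b<n}c_b((F^i_b)^\vee)$. The integrand is pulled back from $\cB$. By \eqref{E:open} we may therefore replace $Z$ by the variety $M_d\times_{X^m}\prod_i\Omega_{w_i}$, which is birational to it over $\cB$. Pushing forward to $M_d$ with Lemma~\ref{lem:schub}, and using \eqref{E:gw}, we obtain the result.

(c) The map $\pi$ has relative dimension $-e$, so (a) and Grothendieck duality give
\begin{equation}\label{E:dual}
R\cHom(\pi_*\cL,\cO_\cB)=\pi_*\cL'[-e].
\end{equation}
Hence $\pi_*\cL$ is zero or is Cohen--Macaulay of codimension $e$. In the second case its support has dimension $\dim Z$, which forces $\pi$ to be generically finite onto its image. Conversely, if $\pi$ is generically finite onto its image, then $\pi_*\cL$ has support $\pi(Z)$.

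(d) By Lemma~\ref{lem:deg}, the sheaf $\pi_*\cL$ lies in $\Pol_0(\cB)$. Since $R\Gamma(\cB,\cO_\cB)=\C$, every object of this category is a direct sum of shifts of $\cO_\cB$. So $\pi_*\cL$ is a trivial vector bundle, and by \eqref{E:dual} so is $\pi_*\cL'$. Their rank is $\deg\pi$, which we take to be $0$ if $\pi$ is not dominant, and (b) computes this rank.
\end{proof}

\begin{Remark}
If $e<0$, part (c) shows that $\cL$ is acyclic on a general fiber $Y$ of $\pi$. For $e=-1$ the fiber is a smooth curve, and Riemann--Roch gives the untwisted Euler characteristic as $\chi(Y,\cO_Y)=-\deg\cL|_Y$.
\end{Remark}

\section{Strange duality}\label{sec:sd}

In this section $e=0$. Write a point of $Z\times Z$ as a pair of chains $S_\bullet\subset E$ and $S'_\bullet\subset E'$ on $C$. On $C\times Z\times Z$, let $\mathcal H$ be the kernel of
\[
\bigoplus_{j=1}^k\cHom\bigl(\cS_j,E'/\cS'_j\bigr)\longrightarrow\bigoplus_{j=1}^{k-1}\cHom\bigl(\cS_j,E'/\cS'_{j+1}\bigr),\qquad
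(\psi_j)\mapsto\bigl(\overline{\psi_j}-\psi_{j+1}|_{\cS_j}\bigr),
\]
where $\overline{\psi_j}$ is the reduction of $\psi_j$ modulo $\cS'_{j+1}$. This map is triangular with surjective diagonal entries. So $\mathcal H$ has a filtration with quotients $\cHom(\cS_j,\cS'_{j+1}/\cS'_j)$, it is flat over $Z\times Z$, and its formation commutes with base change.

The complex $R\Gamma(C,\mathcal H)$ is thus perfect of amplitude $[0,1]$. By \eqref{E:T} its class is $\bT_{Z/\cB}$, which has rank $-e=0$. Locally it is given by a square matrix, and by \eqref{E:LL} the determinants of these matrices define a section
\[
\vartheta\in H^0(Z\times Z,\cL\boxtimes\cL')=\bV\otimes\bV'.
\]
This section vanishes at a pair of chains exactly when there is a nonzero compatible family of maps $\psi_j\colon S_j\to E'/S'_j$.

\begin{Theorem}\label{thm:sd}
The section $\vartheta$ induces an isomorphism $(\bV')^\vee\to\bV$. If $z_1,\dots,z_c$ are the points of a general fiber of $\pi$, then the sections $\vartheta(-,z_1),\dots,\vartheta(-,z_c)$ form a basis of $\bV$. Pullback along $Z\to\cM$ is an isomorphism $H^0(\cM,\cL)\to\bV$.
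\end{Theorem}

\begin{proof}
A general fiber consists of $c=\deg\pi$ reduced points. They are chains in one parabolic bundle $E$.

For the pair $(z_a,z_b)$, the natural maps $S_j\to E/S'_j$ form a compatible family. If they all vanish, then $S_j\subset S'_j$ for every $j$. These sheaves have the same class, so they are equal and $a=b$. Hence $\vartheta(z_a,z_b)=0$ for $a\ne b$.

For $a=b$, the compatible families $S_j\to E/S_j$ form the tangent space at $z_a$ to the scheme of chains in $E$, that is, to the fiber of $\pi$. This space is zero, so $\vartheta(z_a,z_a)\ne0$.

The matrix $(\vartheta(z_a,z_b))$ is therefore diagonal and invertible. So the sections $\vartheta(-,z_b)$ are linearly independent, and the tensor $\vartheta$ has rank at least $c$. Since $\dim\bV=\dim\bV'=c$ by Theorem~\ref{thm:main}, the first two assertions follow.

The stack $\cM$ is open in an iterated vector bundle stack over $\prod_{j\le k}\Coh_{\beta_j}$. By Proposition~\ref{prop:smooth} it is smooth and irreducible. The map $Z\to\cM$ is smooth by (P3), hence dominant, and so pullback of sections is injective. The definition of $\mathcal H$ uses only $\cS_1\subset\dots\subset\cS_k$ from the first factor, and $\cL=\bigotimes_j\det\RHom_C(\cS_j,\beta_{j+1})^{-1}$ on $\cM$ as well as on $Z$. Thus each $\vartheta(-,z_b)$ is pulled back from $\cM$, which proves surjectivity.
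\end{proof}

\begin{Remark}
For $k=1$, the section $\vartheta$ is the usual theta pairing between parabolic bundles of ranks $r_1$ and $n-r_1$. Theorem~\ref{thm:sd} then gives a proof of Witten's equality in genus zero which computes neither side. On a curve of positive genus, the line bundle carrying $\vartheta$ involves Poincar\'e bundles on the Jacobian and is not an external product, so our argument does not apply there.
\end{Remark}

\begin{thebibliography}{99}\itemsep=0pt\small
\bibitem{Agn} Agnihotri S., Quantum cohomology and the Verlinde algebra, Ph.D. thesis, University of Oxford, 1995.
\bibitem{AHMOX} Amini K., Huq-Kuruvilla I., Mihalcea L.C., Orr D., Xu W., Toda-type presentations for the quantum K theory of partial flag varieties, \emph{SIGMA} \textbf{21} (2025), 098, arXiv:2504.07412.
\bibitem{BelInv} Belkale P., Invariant theory of $\GL(n)$ and intersection theory of Grassmannians, \emph{Int. Math. Res. Not.} (2004), 3709--3721.
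\bibitem{BelSD} Belkale P., The strange duality conjecture for generic curves, \emph{J. Amer. Math. Soc.} \textbf{21} (2008), 235--258.
\bibitem{BEST} Berget A., Eur C., Spink H., Tseng D., Tautological classes of matroids, \emph{Invent. Math.} \textbf{233} (2023), 951--1039.
\bibitem{Bor} Borne N., Fibr\'es paraboliques et champ des racines, \emph{Int. Math. Res. Not.} (2007), rnm049.
\bibitem{BCMP} Buch A.S., Chaput P.-E., Mihalcea L.C., Perrin N., Positivity in equivariant quantum $K$-theory of $G/P$, arXiv:2612.35179.
\bibitem{CF} Ciocan-Fontanine I., On quantum cohomology rings of partial flag varieties, \emph{Duke Math. J.} \textbf{98} (1999), 485--524.
\bibitem{DSW} Derksen H., Schofield A., Weyman J., On the number of subrepresentations of a general quiver representation, \emph{J. Lond. Math. Soc.} \textbf{76} (2007), 135--147.
\bibitem{ES} Eisenbud D., Schreyer F.-O., Resultants and Chow forms via exterior syzygies, \emph{J. Amer. Math. Soc.} \textbf{16} (2003), 537--579.
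\bibitem{Ful} Fulton W., Flags, Schubert polynomials, degeneracy loci, and determinantal formulas, \emph{Duke Math. J.} \textbf{65} (1992), 381--420.
\bibitem{FP} Fulton W., Pandharipande R., Notes on stable maps and quantum cohomology, in Algebraic Geometry, Santa Cruz 1995, \emph{Proc. Sympos. Pure Math.}, Vol.~62, Part~2, 1997, 45--96.
\bibitem{GHS} Garc\'ia-Prada O., Heinloth J., Schmitt A., On the motives of moduli of chains and Higgs bundles, \emph{J. Eur. Math. Soc.} \textbf{16} (2014), 2617--2668.
\bibitem{GL} Geigle W., Lenzing H., A class of weighted projective curves arising in representation theory of finite dimensional algebras, \emph{Lecture Notes in Math.}, Vol.~1273, Springer, 1987, 265--297.
\bibitem{Hei} Heinloth J., Coherent sheaves with parabolic structure and construction of Hecke eigensheaves for some ramified local systems, \emph{Ann. Inst. Fourier} \textbf{54} (2004), 2235--2325.
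\bibitem{Kim} Kim B., On equivariant quantum cohomology, \emph{Int. Math. Res. Not.} (1996), 841--851.
\bibitem{KP} Kim B., Pandharipande R., The connectedness of the moduli space of maps to homogeneous spaces, in Symplectic Geometry and Mirror Symmetry, World Scientific, 2001, 187--201.
\bibitem{Lam} Lam T., A combinatorial rule for Schubert multiplication, arXiv:2612.22673.
\bibitem{MO} Marian A., Oprea D., The level-rank duality for non-abelian theta functions, \emph{Invent. Math.} \textbf{168} (2007), 225--247.
\bibitem{MOS} Marian A., Oprea D., Sam S.V., On the cohomology of tautological bundles over Quot schemes of curves, arXiv:2211.03923.
\bibitem{RZ} Ruan Y., Zhang M., Verlinde/Grassmannian correspondence and rank 2 $\delta$-wall-crossing, arXiv:1811.01377.
\bibitem{Str} Str\o mme S.A., On parametrized rational curves in Grassmann varieties, \emph{Lecture Notes in Math.}, Vol.~1266, Springer, 1987, 251--272.
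\bibitem{Wat} Watanabe M., Tensor product of Kra\'skiewicz and Pragacz modules, \emph{J. Algebra} \textbf{443} (2015), 422--429.
\bibitem{Wey} Weyman J., Cohomology of vector bundles and syzygies, Cambridge University Press, 2003.
\bibitem{Witten} Witten E., The Verlinde algebra and the cohomology of the Grassmannian, arXiv:hep-th/9312104.
\end{thebibliography}

\end{document}
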